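\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\epsilon}

\title{On the curvature of the Kähler-Einstein metric at weakly pseudoconvex points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the complete Kähler-Einstein metric of every smoothly bounded pseudoconvex domain in $\C^2$ has bounded curvature, and that near the boundary the bound is an absolute constant. No finite type condition is assumed. We also give examples with real algebraic boundary showing that the curvature can be unbounded in every dimension $n\geq 3$, and that in $\C^2$ the holomorphic sectional curvature can be positive arbitrarily close to the boundary.
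\end{abstract}
\maketitle

\section*{Introduction}
By the work of S.-Y. Cheng and S.-T. Yau \cite{CY}, completed by N. Mok and S.-T. Yau \cite{MY}, a bounded pseudoconvex domain $\Omega\subset\C^n$ carries a unique complete Kähler-Einstein metric $(g_{i\bar j})$ of Ricci curvature $-1$. Its potential $g$ solves
\begin{equation}\label{MA}
\det(g_{i\bar j})=e^{g}\quad\text{on }\Omega .
\end{equation}
If $\partial\Omega$ is smooth and strictly pseudoconvex, the curvature tensor $\Rm$ of this metric is asymptotic to that of the ball \cite{CY}. After earlier work of J. Bland \cite{Bla1}, S. Gontard \cite{Gon1} showed that this holds at each smooth strictly pseudoconvex boundary point of an arbitrary bounded pseudoconvex domain.

These results rest on the approximate solutions of \eqref{MA} found by C. Fefferman, which are not available at weakly pseudoconvex points. At such points the curvature has been studied on domains with many symmetries: it is negatively pinched on Thullen domains \cite{Bla2}, and in certain approach regions of the tubes $\{\re z_1+(\re z_2)^{2m}<0\}$ \cite{Gon2}. It is also known to be bounded if the squeezing function is bounded away from zero \cite{Yeu}, for instance on convex domains \cite{KZ}, or if $\Omega$ has a complete Kähler metric of negatively pinched holomorphic sectional curvature \cite{WY}. This leaves two basic questions about a general smoothly bounded pseudoconvex domain. Is the curvature bounded? Is it negative near the boundary, at least if the boundary has finite type? We answer both. Our main result is the following:

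\begin{thm}\label{Main}
There is an absolute constant $C_0$ such that the Kähler-Einstein metric of every bounded pseudoconvex domain $\Omega\subset\C^2$ with boundary of class $\mathcal C^\infty$ satisfies
\[
\limsup_{p\to\partial\Omega}|\Rm|(p)\leq C_0 .
\]
In particular, this metric has bounded curvature.
\end{thm}

The boundary may contain points of infinite type, complex curves and Levi flat pieces. For example, Theorem \ref{Main} applies to the smooth worm domains. The closest earlier result that we know is due to J. McNeal \cite{McN}, who bounded the curvature of the Bergman metric near a point of finite type in $\C^2$ by a constant depending on the domain.

It follows that $e^g$ is comparable to the density of the Kobayashi-Eisenman volume,
\[
V_\Omega(p):=\inf\left\{|\det F'(0)|^{-2}\ :\ F:\mathbb B^2\to\Omega\text{ holomorphic},\ F(0)=p\right\}.
\]

\begin{cor}\label{Cor}
Let $\Omega$ be as in Theorem \ref{Main}. Then all the covariant derivatives of $\Rm$ are bounded, and there is a constant $C$ with the following property. For every $p\in\Omega$ there is a holomorphic map $F:\mathbb B^2\to\Omega$ with $F(0)=p$ which pulls back the Kähler-Einstein metric to a metric lying between $C^{-1}I$ and $CI$. Moreover $C^{-1}V_\Omega\leq e^g\leq CV_\Omega$.
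\end{cor}

Theorem \ref{Main} is false in every higher dimension, even for real algebraic boundaries:

\begin{thm}\label{High}
Let $n\geq3$ and
\[
\Omega=\left\{z\in\C^n\ :\ |z_1|^6+|z_1z_2|^2+|z_2|^6+|z_3|^2+\dots+|z_n|^2<1\right\}.
\]
In every neighborhood of $(0,\dots,0,1)$, the holomorphic sectional curvature of the Kähler-Einstein metric of $\Omega$ is unbounded from above and from below. Consequently, $\Omega$ carries no complete Kähler metric with negatively pinched holomorphic sectional curvature.
\end{thm}

This domain is a bounded version of the one on which G. Herbort found a logarithmic factor in the growth of the Bergman kernel \cite{Her1}. For a smooth domain whose Bergman metric has unbounded curvature, see \cite{Her2}. Finally, in dimension two the negativity found in \cite{Bla2,Gon2} does not extend to all domains of finite type:

\begin{thm}\label{Sign}
There is a bounded pseudoconvex domain $\Omega\subset\C^2$ with smooth real algebraic boundary, together with points $p_j\to q\in\partial\Omega$ and vectors $v_j\neq0$, such that the holomorphic sectional curvature of the Kähler-Einstein metric at $p_j$ in the direction $v_j$ has a positive limit.
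\end{thm}

The proof of Theorem \ref{Main} does not compare $\Omega$ with a model domain. We show instead that near the boundary the metric has an approximate symmetry, namely the flow in the direction missing from the complex tangent space. The error is a fixed positive power of the boundary distance $\delta$, whereas our a priori estimates lose only an arbitrarily small power of $\delta$. The symmetry therefore survives in any blow-up limit of the curvature. Dividing such a limit by a very short translation makes its $L^2$ curvature small on any given ball, and the $\epsilon$-regularity theorem of J. Cheeger and G. Tian \cite{CT} forces the limit to be flat. The argument uses the smoothness of the whole boundary, and we do not obtain a local version of Theorem \ref{Main}. We also leave open whether the domain in Theorem \ref{Sign} can be convex.

Section 1 collects general facts about Einstein metrics. In Section 2 we prove the a priori estimates and approximate the flow by holomorphic maps. In Section 3 we establish the approximate symmetry and deduce Theorem \ref{Main} and Corollary \ref{Cor}. Sections 4 and 5, which depend only on Section 1, contain the proofs of Theorems \ref{High} and \ref{Sign}.

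\section{Preliminaries and notations}

\subsection{Estimates for Kähler-Einstein metrics}
In this subsection, $\Omega$ and $\Omega'$ are domains in $\C^n$ biholomorphic to bounded pseudoconvex domains, and $g$, $g'$ are the potentials \eqref{MA} of their complete Kähler-Einstein metrics. The distance $d$, the balls $B(x,r)$ and the volume refer to the Riemannian metric $2g_{i\bar j}dz_id\bar z_j$. We write $\Delta u=g^{i\bar j}u_{i\bar j}$ and $|\partial u|^2=g^{i\bar j}u_i\overline{u_j}$. Since the Ricci curvature is $-1$, the comparison theorem gives
\begin{equation}\label{Comp}
2\Delta d(x,\cdot)\leq(2n-1)\left(1+\frac1{d(x,\cdot)}\right)
\end{equation}
in the barrier sense. By Calabi's trick, this is enough for all our applications of the maximum principle.

The first lemma gathers local forms of Yau's Schwarz lemma \cite{Yau}.

\begin{lem}\label{Schwarz}
There is a constant $C=C(n)$ such that the following hold for every ball $B=B(x,r)$.
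\begin{enumerate}
\item If $F:B\to\Omega'$ is holomorphic, then $g'(F(x))+\log|\det F'(x)|^2\leq g(x)+C(r^{-1}+r^{-2})$. The last term can be omitted if $F$ maps all of $\Omega$ to $\Omega'$.
\item If $r\leq1$, $f$ is holomorphic on $B$, and a smooth real function $U$ satisfies $|U|\leq A$ and $\Delta U\geq|\partial f|^2$ on $B$, then $|\partial f|^2(x)\leq CAr^{-2}$.
\item If $r\leq1$ and $f$ is holomorphic on $B$, then $|\partial f|(x)\leq Cr^{-1}\sup_B|\re f|$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $u\geq0$ satisfies $\Delta\log u\geq au-1$ on $\{u>0\}$, with $a>0$. Shrinking $r$ slightly, we may assume that $u$ is continuous on $\overline B$. Let $\chi=1-d(x,\cdot)^2/r^2$. At a positive maximum of $\chi^2u$ we have
\[
0\geq au-1+2\chi^{-1}\Delta\chi-2\chi^{-2}|\partial\chi|^2 .
\]
By \eqref{Comp}, this gives $au(x)\leq1+C(r^{-1}+r^{-2})$.

For (1), take $u^n=e^{g'\circ F-g}|\det F'|^2$. The arithmetic-geometric mean inequality gives the hypothesis with $a=1$. For (2), Bochner's formula gives $\Delta\log|\partial f|^2\geq-1$, so we can take $u=|\partial f|^2e^{U/A}$ and $a=(eA)^{-1}$. Part (3) follows from (2) with $U=2(\re f)^2$.
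\end{proof}

In particular, if $\Omega$ is bounded, the Euclidean distance is at most a constant times $d$.

\begin{lem}\label{Harnack}
Let $n=2$, and let $v>0$ be a smooth function on $\Omega$ with $\Delta v\leq0$. For $x,y\in\Omega$ and $\sigma>0$,
\[
v(y)\geq\left(\frac{\sigma}{\sigma+d(x,y)}\right)^2e^{-6d(x,y)}\inf_{B(x,\sigma)}v .
\]
\end{lem}

\begin{proof}
Let $G(s)=s^{-2}e^{-6s}$. Then $G'<0$ and $G''+3(1+s^{-1})G'=18G>0$. By \eqref{Comp}, the function $G(d(x,\cdot))$ is strictly subharmonic away from $x$, and it tends to $0$ at infinity. The maximum principle gives $v\geq G(\sigma)^{-1}G(d(x,\cdot))\inf_{B(x,\sigma)}v$ outside $B(x,\sigma)$, which implies the result.
\end{proof}

We will need that the constants in Calabi's third order estimate depend polynomially on the ellipticity (compare \cite{SW}).

\begin{lem}\label{Calabi}
Let $M\geq2$. Suppose that $g$ is smooth on the Euclidean ball $\{|\zeta|<4/M\}$, that $e^{-g}\det(g_{i\bar j})$ is constant, and that $M^{-1}I\leq(g_{i\bar j})\leq MI$. Then for every $k\geq1$ the Euclidean derivatives of $g$ satisfy $|D^kg|\leq M^{N_k}$ on $\{|\zeta|\leq1/M\}$, where $N_k$ depends only on $k$ and $n$.
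\end{lem}

\begin{proof}
Let $\Gamma$ be the difference between the Levi-Civita connection and the flat one, and let $S=|\Gamma|^2$. Calabi's identity and Bochner's formula for the coordinate vector fields give
\[
\Delta S\geq|\nabla\Gamma|^2+|\overline\nabla\Gamma|^2-CS,\qquad \Delta\sum_i g_{i\bar i}\geq M^{-1}S .
\]
Let $\chi$ be a Euclidean cutoff supported in $\{|\zeta|<3/M\}$ and equal to $1$ on $\{|\zeta|\leq2/M\}$, with $|\partial\chi|^2+|\Delta\chi|\leq CM^3$. Then $\Delta(\chi^2S)\geq-CM^3S$, so $\chi^2S+CM^4\sum g_{i\bar i}$ is subharmonic and $\chi^2S\leq CM^5$. Thus the first derivatives of the $g_{i\bar j}$, and by the equation those of $g$, are bounded by a power of $M$. Now apply the Schauder estimates repeatedly to the equations $\Delta g_l=g_l$. Around each point, a linear change of variables which is bounded together with its inverse by a power of $M$ reduces this to uniformly elliptic equations with uniformly Lipschitz coefficients on the unit ball. Constants are absorbed in powers of $M$ because $M\geq2$.
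\end{proof}

\subsection{Einstein manifolds of real dimension four}
We use the following result, which is the scale invariant form of \cite[Theorem 0.8]{CT}. It assumes no lower bound on the volume.

\begin{prop}[Cheeger-Tian]\label{ChT}
There are absolute constants $\ep_0,C_1>0$ with the following property. Let $Y$ be a complete Einstein $4$-manifold with Einstein constant $\lambda$, let $y\in Y$, and let $r>0$ satisfy $|\lambda|r^2\leq3$. If $\int_{B(y,r)}|\Rm|^2\leq\ep_0$, then $|\Rm|(y)\leq C_1r^{-2}$.
\end{prop}

By a \emph{curvature invariant} we mean a function obtained by a complete metric contraction of a tensor product of tensors $\nabla^k\Rm$, $k\geq0$. There are countably many of them. The next statement is in the spirit of the Liouville theorems of M. Anderson \cite{And} and B. Weber \cite{Web} for Ricci-flat metrics with a Killing field.

\begin{prop}\label{Flat}
Let $Y$ be a complete connected Ricci-flat $4$-manifold. Assume that $Y$ contains an unbounded connected set on which every curvature invariant is constant. Then $Y$ is flat.
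\end{prop}

\begin{proof}
Let $p$ be a point of this set, and let $O$ be the set of all points at which every curvature invariant takes the same value as at $p$. Let $\pi:\tilde Y\to Y$ be the universal cover, $\tilde p\in\pi^{-1}(p)$, and let $G$ be the isometry group of $\tilde Y$.

We first show that $\pi^{-1}(O)=G\tilde p$. Let $y\in\pi^{-1}(O)$. By Weyl's theorem, complete contractions span the polynomial invariants of the orthogonal group, and these separate orbits because the group is compact. So for each $k$ there is a linear isometry $T_{\tilde p}\tilde Y\to T_y\tilde Y$ preserving $\Rm,\dots,\nabla^k\Rm$. By compactness, one linear isometry works for all $k$. Since $\tilde Y$ is real analytic \cite{DK}, complete and simply connected, it is the differential of an element of $G$ \cite[Chapter VI, Sections 6 and 7]{KN}. This proves one inclusion, and the other is clear.

The Lie group $G$ acts properly, so $G\tilde p$ is a closed submanifold whose components are orbits of the identity component $G_0$. Hence $O$ is a submanifold covered by $G\tilde p$, and its component through $p$ is $\pi(G_0\tilde p)$. This component is unbounded, so $G_0$ is not compact. Therefore $G_0$ contains a closed subgroup $(\gamma_t)$ isomorphic to $\R$ \cite{Iwa}. This subgroup acts properly, and it acts freely since its stabilizers are compact.

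For an integer $j\geq1$, let $Y_j$ be the quotient of $\tilde Y$ by the group generated by $\gamma_{1/j}$. It is a complete Ricci-flat manifold. Fix $y\in\tilde Y$ and $r>0$, and let $y_j$ be the image of $y$ in $Y_j$. Every point of $B(y_j,r)$ has at least $j$ preimages in the bounded set $E=\bigcup_{0\leq t\leq1}\gamma_t(B(y,r))$. Thus
\[
\int_{B(y_j,r)}|\Rm|^2\leq\frac1j\int_E|\Rm|^2\leq\ep_0
\]
for large $j$. Proposition \ref{ChT} gives $|\Rm|(y)\leq C_1r^{-2}$, and $r$ is arbitrary.
\end{proof}

\section{A priori estimates and construction of local holomorphic flows}

In Sections 2 and 3, $\Omega\subset\C^2$ is a bounded pseudoconvex domain with $\mathcal C^\infty$ boundary. By the theorem of K. Diederich and J. E. Fornæss \cite{DF}, there are a smooth defining function $\rho$ and $\eta\in(0,1)$ such that $-(-\rho)^\eta$ is plurisubharmonic on $\Omega$. Lemma \ref{Harnack} then applies to $v=(-\rho)^\eta$. We assume $\rho>-1$ and write
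\[
\delta(p)=-\rho(p),\qquad \ell(p)=-\log\delta(p).
\]

We work with an integer $m\geq40$ and put $\ep=1/m$. Positive constants $c,C$, and the meaning of ``$\delta$ small'', may depend on $\Omega$, $\rho$, $m$ and on the number of derivatives considered, but not on the base point. \emph{Exponents denoted by $N$ or $N_k$ never depend on $m$.}

\subsection{Estimates with an arbitrarily small loss}
Let $p\in\Omega$ with $\delta=\delta(p)$ small. We use the coordinates of D. Catlin \cite{Cat}. After an affine change of variables, followed by a substitution $w\mapsto w+\sum_{j=2}^{m-1}c_jz^j$ which removes the harmonic terms, we have coordinates $(z,w)$ centered at $p$ in which
\begin{equation}\label{Taylor}
\rho=-\delta+2\re w+P(z)+O\left(|z|^m+|w|(|z|+|w|)\right),\qquad P(z)=\sum_{\substack{j,k\geq1\\ j+k<m}}a_{jk}z^j\bar z^k .
\end{equation}
The change of coordinates is a polynomial automorphism of $\C^2$ with constant Jacobian. Its coefficients and those of its inverse are bounded uniformly in $p$. We keep the letter $g$ for the same function on $\Omega$, so that \eqref{MA} holds in the new coordinates up to a constant factor. Set
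\[
J(s)=\sum|a_{jk}|s^{j+k},\qquad \tau=\max\{s\in[0,\delta^\ep]:J(s)\leq\delta\},\qquad \zeta=\left(\frac z\tau,\frac w\delta\right),\qquad M=\delta^{-9\ep}.
\]
We have $c\delta^{1/2}\leq\tau\leq\delta^\ep$. Since $\tau^m\leq\delta$, Taylor's formula shows that
\begin{equation}\label{Disc}
\zeta_1\mapsto\delta^{-1}\rho(\tau\zeta_1,0)\quad\text{is bounded in }\mathcal C^k(\{|\zeta_1|\leq2\})\text{ for every }k .
\end{equation}
We call a point $x$ \emph{admissible} if $\delta(x)=\delta$, $|\zeta_1(x)|\leq1$ and $|\zeta_2(x)|\leq2\delta^{-\ep}$. The point $p$ itself is admissible.

\begin{prop}\label{Rough}
If $\delta$ is small and $x$ is admissible, then:
\begin{enumerate}
\item $|w|+J(|z|)\leq\delta^{1-2\ep}$ on $B(x,\delta^{2\ep}/16)$.
\item The set $E_x=\{|\zeta-\zeta(x)|\leq1/M\}$ contains $B(x,M^{-2})$. On $E_x$ we have $\delta/2\leq-\rho\leq2\delta$ and, in the coordinates $\zeta$,
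\[
M^{-1}I\leq(g_{i\bar j})\leq MI,\qquad |D^kg|\leq M^{N_k}\quad(k\geq1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
On $B(x,\delta^\ep)$ we have $|z|+|w|\leq C\delta^\ep$, because $d$ dominates the Euclidean distance. For $r\leq\delta^\ep$ let
\[
\mu(r)=\sup_{B(x,r)}\left(|w|+J(|z|)\right).
\]
We claim that, for $\delta$ small,
\begin{equation}\label{Decay}
r\leq\delta^\ep\ \text{ and }\ \mu(r)\geq\delta^{1-2\ep}\quad\Longrightarrow\quad\mu(r/16)\leq16^{-m}\mu(r).
\end{equation}
Suppose that this fails for a sequence of triples $(p,x,r)$ with $\delta\to0$. Write $\mu=\mu(r)$, define $\sigma$ by $J(\sigma)=\mu$, and set
\[
Z=z/\sigma,\qquad W=w/\mu,\qquad Q(Z)=P(\sigma Z)/\mu,\qquad R=2\re W+Q(Z).
\]
If $P=0$, we take instead for $Z$ the zero function and for $Q$ the polynomial $|\cdot|^2$. In both cases $Q$ has no harmonic terms and the moduli of its coefficients have sum $1$. Along a subsequence, $\lambda:=Q_{Z\bar Z}$ converges to a nonzero real polynomial $\lambda_\infty$. On $B(x,r)$ we have $|Z|,|W|\leq1$ and $J(|z|)\leq\mu|Z|^2$. Since $x$ is admissible and $\mu\geq\delta^{1-2\ep}$, both $Z(x)$ and $W(x)$ tend to $0$. By \eqref{Taylor},
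\begin{equation}\label{Rrho}
R=\rho/\mu+O(\delta^\ep)\quad\text{on }B(x,r).
\end{equation}

$\bullet$ \emph{The function $R$ tends to $0$ uniformly on $B(x,r/4)$.} By Lemma \ref{Schwarz}(3), $|\partial R|\leq C/r$ on $B(x,r/2)$. Suppose that $|R(y)|\geq b$ along a subsequence, with $y\in B(x,r/4)$ and $b\in(0,1)$ fixed. Then \eqref{Rrho} gives $-\rho\geq b\mu/4$ on $B(y,cbr)$. Lemma \ref{Harnack} yields $\delta^\eta\geq c(b)\mu^\eta$, which contradicts $\delta/\mu\to0$.

$\bullet$ \emph{The function $Z$ tends to $0$ uniformly on $B(x,r/8)$.} Fix $b>0$. The zeros of $\lambda_\infty$ in the closed unit disc form a compact set of measure zero. Taking the logarithmic potential of a bump function whose support has small area, we find a smooth subharmonic function $\psi$ with $\psi_{Z\bar Z}\geq3$ at these zeros and $|\psi|\leq b$ on the disc. Choose $K>0$ so that $\psi_{Z\bar Z}+K\lambda_\infty^2>2$ on the closed disc, and then a constant $K'$ such that $K'\geq K^2|\lambda_Z|^2$ on the disc along the whole sequence. Let
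\[
U=\psi(Z)+K\lambda(Z)R+K'R^2 .
\]
Since $\Delta R=\lambda|\partial Z|^2$, we have
\[
\Delta U\geq\left(\psi_{Z\bar Z}+K\lambda^2+R\,(K\lambda_{Z\bar Z}+2K'\lambda)\right)|\partial Z|^2-2K|\lambda_Z||\partial Z||\partial R|+2K'|\partial R|^2 .
\]
The sum of the last two terms is at least $-|\partial Z|^2/2$. Far enough in the sequence we thus have $\Delta U\geq|\partial Z|^2$ and $|U|\leq2b$ on $B(x,r/4)$. Lemma \ref{Schwarz}(2) gives $r^2|\partial Z|^2\leq Cb$ on $B(x,r/8)$, with $C$ absolute. As $b$ is arbitrary and $Z(x)\to0$, the assertion follows.

Consequently $2\re W=R-Q(Z)$ tends to $0$ uniformly on $B(x,r/8)$. By Lemma \ref{Schwarz}(3), $r|\partial W|$ tends to $0$ uniformly on $B(x,r/16)$, and hence so does $W$. Therefore $\mu(r/16)/\mu\to0$. This contradiction proves \eqref{Decay}.

Let $j$ be the first integer with $16^{-j}\leq\delta^\ep$, so that $16^{-mj}\leq\delta$ and $16^{-j}\delta^\ep\geq\delta^{2\ep}/16$. The function $\mu$ is nondecreasing and $\mu(\delta^\ep)\leq1$. Applying \eqref{Decay} at most $j$ times, we get $\mu(16^{-j}\delta^\ep)\leq\delta^{1-2\ep}$. This proves (1).

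Either $\tau=\delta^\ep$, or $J(s\tau)\geq s^2\delta$ for all $s\geq1$. In both cases we obtain $|\zeta|\leq C\delta^{-2\ep}$ on $B(x,\delta^{2\ep}/16)$. By Lemma \ref{Schwarz}(3), in the coordinates $\zeta$,
\begin{equation}\label{Lower}
(g_{i\bar j})\geq c\delta^{8\ep}I\quad\text{on }B':=B(x,\delta^{2\ep}/32).
\end{equation}
This implies $B(x,M^{-2})\subset E_x$. By \eqref{Disc} and $\tau\leq\delta^\ep$, the gradient of $\rho/\delta$ with respect to $\zeta$ is bounded on $\{|\zeta_1|\leq2,\ |\zeta_2|\leq3\delta^{-\ep}\}$. So $\delta/2\leq-\rho\leq2\delta$ on a ball $\{|\zeta-\zeta(x)|<2c\}$, which is therefore contained in $\Omega$. By Lemma \ref{Schwarz}(1), $\det(g_{i\bar j})\leq C$ on $\{|\zeta-\zeta(x)|<c\}$. With \eqref{Lower}, this gives $(g_{i\bar j})\leq C\delta^{-8\ep}I$ on the intersection of the latter ball with $B'$. Hence a segment issued from $\zeta(x)$ cannot leave $B'$ before its Euclidean length reaches $c\delta^{6\ep}$. Both bounds on $(g_{i\bar j})$ thus hold on $\{|\zeta-\zeta(x)|<4/M\}$, and Lemma \ref{Calabi} completes the proof.
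\end{proof}

\begin{prop}\label{Coarse}
For every $\gamma>0$ there is a constant $C_\gamma$ such that, for all $x,y\in\Omega$,
\[
\ell(y)\leq(1+\gamma)\ell(x)+C_\gamma\left(1+d(x,y)\right).
\]
\end{prop}

\begin{proof}
Choose $m$ with $36\ep\leq\gamma\eta$. If $\delta(x)$ is small, Proposition \ref{Rough} with $p=x$ gives $-\rho\geq\delta(x)/2$ on $B(x,\delta(x)^{18\ep})$. Lemma \ref{Harnack} then yields $\eta\ell(y)\leq(\eta+36\ep)\ell(x)+8d(x,y)+1$. The remaining points $x$ lie in a compact set, and for them we use Lemma \ref{Harnack} with $\sigma=1$.
\end{proof}

\subsection{The transverse flow}
Fix a smooth $(1,0)$ vector field $X$ near $\partial\Omega$ with $X\rho=1$. The real field $iX-i\overline X$ annihilates $\rho$. Its flow $\phi_t$ is therefore defined near $\partial\Omega$ for all $t\in\R$ and preserves $\rho$. It does not depend on $m$. In the coordinates at $p$, write $X=X^z\partial_z+X^w\partial_w$. Then, for $|t|\leq1$,
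\begin{equation}\label{Flow}
\phi_t(z,w)=(z+itX^z,\,w+itX^w)+t^2E(z,w,t),
\end{equation}
where $X^z$, $X^w$, $E$ and all their derivatives are bounded uniformly in $p$. Also $X^w(0)=1$.

Let $t(p)$ be the first positive time at which $d(p,\phi_t(p))=1$.

\begin{prop}\label{Exit}
For every $\gamma>0$, the time $t(p)$ exists and satisfies $t(p)\leq\delta(p)^{1-\gamma}$ when $\delta(p)$ is small.
\end{prop}

\begin{proof}
Choose $m$ with $11\ep<\gamma$. Let $h=2\delta^{1-2\ep}$ and $p_j=\phi_{jh}(p)$ for the integers $0\leq j\leq\delta^{-9\ep}$. For $j<k$, formula \eqref{Flow} in the coordinates at $p_j$ gives $|w(p_k)|>\delta^{1-2\ep}$. By Proposition \ref{Rough}(1), $d(p_j,p_k)\geq\delta^{2\ep}/16$. By the Bishop-Gromov inequality, $B(p,1)$ contains at most $C\delta^{-8\ep}$ points with this separation. So some $p_j$ lies outside $B(p,1)$, and $t(p)\leq2\delta^{1-11\ep}$.
\end{proof}

The flow is not holomorphic. The next result shows that pseudoconvexity makes it almost holomorphic after a change of time.

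\begin{prop}\label{Hol}
If $\delta=\delta(p)$ is small, there are a holomorphic function $f(z)$ and a smooth function $\kappa(z)$ on $\{|z|\leq\tau/2\}$ with the following properties.
\begin{enumerate}
\item $1/2\leq\kappa\leq2$, $\kappa(0)=1$, and $|\partial\log\kappa|+|\Delta\log\kappa|\leq C$ at $p$.
\item For $|t|\leq\delta^{1-\ep}$, the point $x=\phi_t(p)$ is admissible, and the maps
\[
\Phi_t(z,w)=\phi_{t\kappa(z)}(z,w),\qquad \Psi_t(z,w)=(z,\,w+itf(z))
\]
send $D=\{|\zeta|\leq M^{-2}\}$ into $E_x$. In the coordinates $\zeta$, their derivatives of each positive order are $O(\delta^{-\ep})$ on $D$, and
\begin{equation}\label{Close}
\|\Phi_t-\Psi_t\|_{\mathcal C^2(D)}\leq C\delta^{1/4},\qquad \|g\circ\Phi_t-g\circ\Psi_t\|_{\mathcal C^2(D)}\leq\delta^{1/4}M^N .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Write $a(z)=\rho_w(z,0)=|a|e^{i\vartheta}$, where $a=1+O(|z|)$ and $\vartheta=O(|z|)$. We first show that
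\begin{equation}\label{Harm}
|\vartheta_{\zeta_1\bar\zeta_1}|\leq C\delta^{1/2}\quad\text{for }|\zeta_1|\leq1 .
\end{equation}
Put $w=\delta^{1/2}W$. By \eqref{Disc} and Taylor's formula in $w$, the defining function $\rho/(\delta^{1/2}|a|)$ differs from
\[
r(\zeta_1,W)=2\re(e^{i\vartheta}W)
\]
by $O(\delta^{1/2})$ in $\mathcal C^2(\{|\zeta_1|\leq1,\,|W|\leq2\})$. Moreover $r$ is bounded in $\mathcal C^3$ and $|r_W|=1$. For each $\zeta_1$ there are therefore points of $\partial\Omega$ within $O(\delta^{1/2})$ of the two points $W=\pm ie^{-i\vartheta}$. At these two points a direct computation gives
\[
r_{\zeta_1\bar\zeta_1}|r_W|^2+r_{W\bar W}|r_{\zeta_1}|^2-2\re\left(r_{\zeta_1\bar W}\,r_{\bar\zeta_1}r_W\right)=\mp2\vartheta_{\zeta_1\bar\zeta_1}.
\]
By pseudoconvexity both values are at least $-C\delta^{1/2}$, which proves \eqref{Harm}.

Let $\vartheta_0$ be the harmonic function on $\{|\zeta_1|<1\}$ with the same boundary values as $\vartheta$. Then $|\vartheta_0|\leq C\tau$, and $|\vartheta-\vartheta_0|\leq C\delta^{1/2}$ by \eqref{Harm}. Both functions are bounded in every $\mathcal C^k(\{|\zeta_1|\leq3/4\})$. By interpolation, $\vartheta-\vartheta_0=O(\delta^{1/3})$ in every $\mathcal C^k(\{|\zeta_1|\leq1/2\})$. Let $f$ be the nonvanishing holomorphic function with $\arg f=-\vartheta_0$ and $|f(0)|=1$, and set $\kappa=|af|$.

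The bound $|\vartheta_0|\leq C\tau$ on $\{|z|<\tau\}$ gives $|f_z/f|\leq C$ on $\{|z|\leq\tau/2\}$. As $\log|f|$ is harmonic, $(\log\kappa)_z$ and $(\log\kappa)_{z\bar z}$ are bounded there. Since $|\partial z|\leq C$ by Lemma \ref{Schwarz}(3), we obtain (1).

The following estimates hold in every $\mathcal C^k$ norm with respect to $\zeta$ on $\{|\zeta|\leq1/2\}$. We have $\rho_w=a+O(\delta)$, and $\rho_z=O(\delta/\tau)=O(\delta^{1/2})$ by \eqref{Disc}. The identity $X\rho=1$ gives $X^w=1/a+O(\delta^{1/2})$, hence
\[
\kappa X^w=|f|e^{-i\vartheta}+O(\delta^{1/2})=f+O(\delta^{1/3}).
\]
By \eqref{Flow}, the two components of $\Phi_t-\Psi_t$ in the coordinates $\zeta$ are respectively
\[
O(|t|/\tau)=O(\delta^{1/2-\ep})\qquad\text{and}\qquad O\left(|t|\delta^{-2/3}+t^2\delta^{-1}\right)=O(\delta^{1/3-\ep}).
\]
This proves the first estimate in \eqref{Close}. Since $\Psi_t(\zeta)=(\zeta_1,\zeta_2+it\delta^{-1}f)$ and $\delta^{1/4}M\to0$, it also shows that $x$ is admissible, that the derivatives are $O(\delta^{-\ep})$, and that both maps send $D$ into $E_x$. The second estimate in \eqref{Close} follows from the chain rule and from the bounds for $Dg$, $D^2g$, $D^3g$ on the convex set $E_x$.
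\end{proof}

\section{Boundedness of the curvature}

\subsection{Approximate invariance and consequences}
The following estimate is the central point of the proof. Its exponent is fixed once and for all, so it will absorb the losses of Proposition \ref{Rough} when $m$ is large. Comparing a solution of a Monge-Ampère equation with its holomorphic translates is a classical device (see \cite{BT}). Here the translates exist only locally, and their time parameters do not agree from one point to another. We therefore treat time as an additional variable in the maximum principle.

\begin{prop}\label{Inv}
There is a constant $\alpha\in(0,1/8)$ such that, when $\delta(p)$ is small,
\[
|g(\phi_t(p))-g(p)|\leq\delta(p)^\alpha\quad\text{for all }|t|\leq\delta(p)^{1-\alpha}.
\]
\end{prop}

\begin{proof}
Set $u(y,t)=g(\phi_t(y))-g(y)$. The map $\Psi_t$ of Proposition \ref{Hol} is holomorphic with Jacobian $1$. By \eqref{MA}, the eigenvalues $\lambda_1,\lambda_2$ of $((g\circ\Psi_t)_{i\bar j})$ with respect to $(g_{i\bar j})$ have product $e^{g\circ\Psi_t-g}$. Hence
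\[
\Delta(g\circ\Psi_t-g)=\lambda_1+\lambda_2-2\geq\log(\lambda_1\lambda_2)=g\circ\Psi_t-g .
\]
We fix $m$ so that $9\ep(N+2)\leq1/8$, with $N$ as in \eqref{Close}. Then \eqref{Close} and Proposition \ref{Rough} give
\begin{equation}\label{Sub}
\Delta_y\left[u(y,t\kappa(y))\right]\big|_{y=p}\geq u(p,t)-\delta(p)^{1/8}\quad\text{for }|t|\leq\delta(p)^{1-\ep},
\end{equation}
where $\kappa$ is the function attached to $p$.

Let $p_0\in\Omega$ with $\delta_0=\delta(p_0)$ small, and let $\ell_0=\ell(p_0)$. We apply Proposition \ref{Coarse} with $\gamma=\ep/10$ to the pairs $(p_0,y)$ and $(y,p_0)$. This gives a constant $c_1\in(0,1/10)$, independent of $p_0$, such that
\[
\delta_0^{1+\ep/4}\leq\delta(y)\leq\delta_0^{1-\ep/4}\quad\text{whenever }d(p_0,y)\leq R:=c_1\ell_0 .
\]
Let $t_1=\delta_0^{1-\ep/2}$ and $\mathcal K=\overline{B(p_0,R)}\times[-t_1,t_1]$. On the compact set $\mathcal K$ we have $|t|\leq\delta(y)^{1-\ep}$, so \eqref{Sub} applies at each of its points. Comparing $\Omega$ with an inscribed and a circumscribed Euclidean ball in Lemma \ref{Schwarz}(1), we get $-C\leq g\leq4\ell+C$. Since $\phi_t$ preserves $\ell$, it follows that $u\leq5\ell_0$ on $\mathcal K$.

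For $\beta\in(0,1)$, set $\tilde d=(1+d(p_0,\cdot)^2)^{1/2}$ and
\[
b(y,t)=6\ell_0\left(e^{\beta(\tilde d(y)-R)}+|t/t_1|^\beta\right).
\]
By \eqref{Comp}, $\Delta e^{\beta\tilde d}\leq C\beta e^{\beta\tilde d}$ in the barrier sense. By Proposition \ref{Hol}(1), $\Delta\kappa^\beta\leq C\beta$ at the point $p$ to which $\kappa$ is attached. We can thus fix $\beta$, independently of $p_0$, so that
\begin{equation}\label{Super}
\Delta_y\left[b(y,t\kappa(y))\right]\big|_{y=p}\leq\tfrac12\,b(p,t)\quad\text{for }(p,t)\in\mathcal K .
\end{equation}

Suppose that $u-b$ has a positive maximum on $\mathcal K$, at $(p,t)$. We have $b\geq6\ell_0$ where $d(p_0,y)=R$ or $|t|=t_1$, so $(p,t)$ is an interior point. Since $\kappa(p)=1$, the function $y\mapsto(u-b)(y,t\kappa(y))$ has a local maximum at $p$. By \eqref{Sub} and \eqref{Super},
\[
\delta_0^{1/10}\geq\delta(p)^{1/8}\geq u(p,t)-\tfrac12b(p,t)>\tfrac12b(p,t)\geq3\ell_0\delta_0^{\beta c_1}.
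\]
This is impossible because $\beta c_1<1/10$. Hence $u\leq b$ on $\mathcal K$. In particular,
\[
u(p_0,t)\leq C\ell_0\left(\delta_0^{\beta c_1}+\delta_0^{\beta\ep/4}\right)\quad\text{for }|t|\leq\delta_0^{1-\ep/4}.
\]
This gives the upper bound with any positive $\alpha<\min(\beta c_1,\beta\ep/4)$. The lower bound follows from $u(p_0,t)=-u(\phi_t(p_0),-t)$.
\end{proof}

\begin{prop}\label{InvCurv}
For every curvature invariant $\mathcal I$,
\[
\sup_{0\leq t\leq t(p)}\left|\mathcal I(\phi_t(p))-\mathcal I(p)\right|\longrightarrow0\quad\text{as }p\to\partial\Omega .
\]
\end{prop}

\begin{proof}
In holomorphic coordinates, $\mathcal I$ is a universal polynomial in the $g^{i\bar j}$ and in the derivatives of $g$ of order between $2$ and some integer $k$. We make a new choice of $m$, with $\ep<\alpha$, to be specified at the end. Below, the exponent $N$ may change from line to line but depends only on $\mathcal I$.

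By Proposition \ref{Exit}, we have $t(p)\leq\delta^{1-\ep}$ for $\delta=\delta(p)$ small. Let $0\leq t\leq t(p)$ and $h=g\circ\Psi_t-g$. For $y\in D$ we have $\delta/2\leq\delta(y)\leq2\delta$, hence $|t\kappa(y)|\leq\delta(y)^{1-\alpha}$. Proposition \ref{Inv} and \eqref{Close} give $|h|\leq\delta^\alpha M^N$ on $D$. Propositions \ref{Rough} and \ref{Hol} give $\|h\|_{\mathcal C^{2k}(D)}\leq M^N$. Interpolating on the ball $D$ of radius $M^{-2}$, we obtain
\[
|D^jh|(p)\leq\delta^{\alpha/2}M^N\quad\text{for }j\leq k .
\]
The potential $g\circ\Psi_t$ defines the pullback of the metric by $\Psi_t$, whose inverse matrix is also bounded by $M^N$. Therefore $|\mathcal I(\Psi_t(p))-\mathcal I(p)|\leq\delta^{\alpha/2}M^N$. Finally, the Euclidean gradient of $\mathcal I$ in the coordinates $\zeta$ is at most $M^N$ on $E_{\phi_t(p)}$, so \eqref{Close} gives $|\mathcal I(\phi_t(p))-\mathcal I(\Psi_t(p))|\leq\delta^{1/4}M^N$. Since $M=\delta^{-9/m}$, and neither $\alpha$ nor $N$ depends on the present $m$, it suffices to take $m>18N/\alpha$.
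\end{proof}

\subsection{Proof of Theorem \ref{Main} and Corollary \ref{Cor}}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that no such constant exists. Then there are smoothly bounded pseudoconvex domains $\Omega_j\subset\C^2$, not necessarily distinct, with $\limsup_{p\to\partial\Omega_j}|\Rm|(p)>j^2$. Enumerate the curvature invariants as $\mathcal I_1,\mathcal I_2,\dots$ By Proposition \ref{InvCurv}, there is a compact set $K_j\subset\Omega_j$ such that every $p\notin K_j$ is joined to a point at distance $1$ by a path along which
\begin{equation}\label{Path}
|\mathcal I_k-\mathcal I_k(p)|\leq1/j\quad\text{for }k\leq j .
\end{equation}
Choose $x_j$ with $d(x_j,K_j)>2$ and $|\Rm|(x_j)>j^2$. Let $p_j$ maximize $(1-d(x_j,\cdot))^2|\Rm|$ on $\overline{B(x_j,1)}$, and put $Q_j=|\Rm|(p_j)$ and $s_j=1-d(x_j,p_j)$. Then $p_j\notin K_j$, $s_j^2Q_j\geq j^2$, and $|\Rm|\leq4Q_j$ on $B(p_j,s_j/2)$.

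We multiply the metric of $\Omega_j$ by $Q_j$. The rescaled metrics have Einstein constant $-1/Q_j\to0$, and they satisfy $|\Rm|(p_j)=1$ and $|\Rm|\leq4$ on $B(p_j,j/2)$. Fix $r$ with $r^2>C_1$. For large $j$, Proposition \ref{ChT} forces
\[
\ep_0<\int_{B(p_j,r)}|\Rm|^2\leq16\operatorname{Vol}B(p_j,r).
\]
The injectivity radius at $p_j$ is thus bounded below \cite{CGT}. The metrics are Einstein, so the derivatives of the curvature are bounded as well. By the Cheeger-Gromov compactness theorem, a subsequence converges in the pointed smooth topology to a complete Ricci-flat $4$-manifold $(Y,p_\infty)$ with $|\Rm|(p_\infty)=1$.

The rescaling multiplies each curvature invariant by a negative power of $Q_j\geq1$. So \eqref{Path} still holds along a path which now joins $p_j$ to a point at distance $Q_j^{1/2}\to\infty$. Given $A>0$, stop this path when it first reaches distance $A$, and take a subsequential Hausdorff limit. We obtain a compact connected subset of $Y$ which contains $p_\infty$ and a point at distance $A$, and on which every curvature invariant is constant. The union of these sets is connected and unbounded. By Proposition \ref{Flat}, $Y$ is flat, which is a contradiction.
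\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
A complete Einstein metric of bounded curvature has all the derivatives of its curvature bounded, by the standard interior estimates. By \cite[Theorem 9]{WY}, a complete Kähler metric with this property has quasi-bounded geometry. After a dilation of the source, this provides the maps $F$ in the statement. For such a map, $e^{g(p)}|\det F'(0)|^2$ is bounded below, so $V_\Omega\leq Ce^g$. The inequality $e^g\leq CV_\Omega$ follows from Lemma \ref{Schwarz}(1).
\end{proof}

\section{Proof of Theorem \ref{High}}

The domain $\Omega$ is bounded and pseudoconvex, and its boundary is smooth because the radial derivative of its defining polynomial is positive there. We will exhibit bounded holomorphic functions with large Hessian. Let $p=(0,\dots,0,t)$ with $0<t<1$, and put $\delta=1-t^2$ and $L=\frac1{12}\log(1/\delta)$.

$\bullet$ \emph{The volume form at $p$.} For a small constant $b>0$, the map
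\[
u\longmapsto\left(b\delta^{1/4}e^{Lu_1},\ b\delta^{1/4}(1+u_2)e^{-Lu_1},\ \left(b\delta^{1/2}u_j\right)_{3\leq j<n},\ t+b\delta u_n\right)
\]
sends the unit polydisc into $\Omega$. Indeed, its image satisfies $|z_1|,|z_2|\leq2b\delta^{1/6}$ and $|z_1z_2|\leq2b^2\delta^{1/2}$. Its Jacobian at $0$ is $b^nL\delta^{n/2}$. By Lemma \ref{Schwarz}(1), $e^g\leq C\delta^{-n}L^{-2}$ at the image $p'$ of $0$. The function $g$ is plurisubharmonic and invariant under the rotations of the coordinates. The submean value inequality in the variables $(z_1,z_2)$ thus gives $g(p)\leq g(p')$. By the same invariance, $(g_{i\bar j}(p))$ is diagonal. Hence
\begin{equation}\label{Vol}
\prod_{j=1}^n g_{j\bar j}(p)\leq C\delta^{-n}L^{-2}.
\end{equation}

$\bullet$ \emph{The metric at $p$.} Since $\delta(1-|z_n|^2)\leq|1-tz_n|^2$, the holomorphic functions
\[
\frac{z_n-t}{1-tz_n},\qquad \frac{\delta^{1/2}z_j}{1-tz_n}\quad(3\leq j<n),\qquad F=\frac{\delta^{1/2}z_1z_2}{1-tz_n}
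\]
are bounded by $1$ on $\Omega$. Lemma \ref{Schwarz}(3) gives $g_{n\bar n}(p)\geq c\delta^{-2}$, $g_{j\bar j}(p)\geq c\delta^{-1}$ for $3\leq j<n$, and $|\partial F|\leq C$ on $\Omega$. By \eqref{Vol}, $g_{1\bar1}(p)g_{2\bar2}(p)\leq C\delta^{-1}L^{-2}$. Now $\partial F(p)=0$ and $F_{z_1z_2}(p)=\delta^{-1/2}$. Therefore the covariant Hessian $H=\nabla\partial F$ satisfies
\begin{equation}\label{Hess}
|H|^2(p)\geq cL^2 .
\end{equation}

$\bullet$ \emph{The curvature near $p$.} Let $Q=1+\sup_{B(p,1)}|\Rm|$. On $B(p,1)$, Bochner's formulas give
\[
\Delta|\partial F|^2=|H|^2-|\partial F|^2,\qquad \Delta|H|^2\geq|\nabla H|^2+|\overline\nabla H|^2-CQ|H|^2 .
\]
No derivative of $\Rm$ appears, because the curvature tensor of an Einstein metric is divergence free. Let $\chi=1-d(p,\cdot)^2$. For a large constant $A$, the function $U=\chi^2|H|^2+AQ|\partial F|^2$ satisfies $\Delta U\geq Q(|H|^2-C)$ in the barrier sense. At a maximum of $U$ on $\overline{B(p,1)}$ we thus have $\chi=0$ or $|H|^2\leq C$. It follows that $|H|^2(p)\leq CQ$, and \eqref{Hess} gives
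\[
1+\sup_{B(p,1)}|\Rm|\geq c(\log\delta)^2 .
\]
By the Schwarz lemma, $z_n$ maps $B(p,1)$ into a Poincaré disc of fixed radius centered at $t$. So these balls shrink to $(0,\dots,0,1)$ as $t\to1$, and $|\Rm|$ is unbounded near this point.

At each point, the holomorphic sectional curvature determines $\Rm$, and its mean over the unit sphere is a constant depending only on $n$. On a finite dimensional space of continuous functions of mean zero, both the maximum and the opposite of the minimum are comparable to any norm. Hence the holomorphic sectional curvature is unbounded on both sides.

Finally, by \cite[Theorem 3]{WY}, if a manifold has a complete Kähler metric with holomorphic sectional curvature between two negative constants, then its complete Kähler-Einstein metric has bounded curvature. This gives the last assertion. \qed

\section{Proof of Theorem \ref{Sign}}

We first find a polynomial model with a point of positive curvature.

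\begin{lem}\label{Model}
There is a real polynomial $P(Z)$ in $|Z|^2$, of degree $2l\geq4$ in $(Z,\bar Z)$, with $P(0)=0$ and $P_{Z\bar Z}\geq c(1+|Z|)^{2l-2}$, such that the Kähler-Einstein metric of $\Omega_P=\{\im W>P(Z)\}$ has positive holomorphic sectional curvature in some direction at some point.
\end{lem}

Such a polynomial satisfies $P\geq c|Z|^2$. So $\Omega_P$ lies in a Siegel domain and is biholomorphic to a bounded pseudoconvex domain.

\begin{proof}
For a large number $\Lambda$, consider the radial subharmonic function
\[
P_0(Z)=\max\left(0,\ 4+\Lambda^{-1}\log|Z|,\ 4+\log|Z|\right).
\]
Mollify it radially. Approximate the Laplacian of the result uniformly on $\{|Z|\leq e^4\}$ by $S(|Z|^2)^2+\theta$, where $S$ is a nonconstant real polynomial and $\theta>0$, and integrate radially from the origin. We obtain a polynomial $P$ of the required form which is as close to $P_0$ as we wish on this disc.

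For $y>0$ define $h(y)$ by $P(e^{h(y)})=y$. Since $P$ is an increasing convex function of $\log|Z|$, the function $h$ is increasing and concave. We choose $P$ so that, on $[1,6]$, $h$ differs by at most $1$ from the corresponding function for $P_0$, namely
\[
h_0(y)=\min\left(\Lambda(y-4),\ y-4\right).
\]

Let $g$ be the potential of $\Omega_P$ and $G(y)=g(0,iy)$. Fix $y\in[2,6]$. By concavity, the map
\[
(Z,W)\longmapsto\left(Ze^{-h(y)+ih'(y)(W-iy)},\ W\right)
\]
sends $\Omega_P$ into the product of the unit disc and the upper half-plane. On the other hand, $\Omega_P$ contains the bidisc $\{|Z|<e^{h(y-1/\Lambda)},\ |W-iy|<1/\Lambda\}$, and concavity gives
\[
h(y)-h(y-1/\Lambda)\leq\Lambda^{-1}\left(h(y)-h(y-1)\right)\leq3 .
\]
Applying Lemma \ref{Schwarz}(1) twice, we get, with an absolute constant $C$,
\[
-C\leq G(y)+2h_0(y)\leq2\log\Lambda+C .
\]
Consequently, for $\Lambda$ large,
\[
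G(2)-4G(3)+6G(4)-4G(5)+G(6)=-4\Lambda+O(\log\Lambda)<0 .
\]
Thus the positive function $G''$ is not convex, so $\log G''$ is not convex either, and $(\log G'')''(y_*)<0$ for some $y_*>0$.

The potential $g$ does not depend on $\re W$, so the metric induced on the curve $\{Z=0\}$ is $\frac12G''(\im W)|dW|^2$. Its Gaussian curvature is positive at $iy_*$. This curve is totally geodesic, being the fixed point set of the rotations in $Z$. Its Gaussian curvature is therefore a holomorphic sectional curvature of $\Omega_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sign}]
Let $\hat P(z,s)=s^{2l}P(z/s)$. This is a homogeneous polynomial of degree $2l$ in $(z,\bar z,s)$, with
\[
\hat P(0,s)=0,\qquad \hat P_{z\bar z}\geq c(|z|+|s|)^{2l-2},\qquad \hat P\geq c|z|^{2l}.
\]
For a small constant $\nu>0$, set
\[
\rho(z,w)=|w|^2-\im w+\hat P(z,\nu\re w),\qquad \Omega=\{\rho<0\}.
\]
Then $\Omega$ is a Hartogs domain over the disc $\{|w|^2<\im w\}$, and it is bounded uniformly in $\nu$. Its boundary is smooth, since $\rho_z\neq0$ for $z\neq0$ and $\rho(0,w)=|w|^2-\im w$. With $r=|z|+\nu|\re w|$, we have on $\overline\Omega$
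\[
\rho_{z\bar z}\geq cr^{2l-2},\qquad |\rho_{z\bar w}|\leq C\nu r^{2l-2},\qquad \rho_{w\bar w}\geq1-C\nu^2 .
\]
We fix $\nu$ so small that the complex Hessian of $\rho$ is nonnegative on $\overline\Omega$. Then $\Omega$ is pseudoconvex.

For small $s>0$, let $w_s$ be the point near $0$ with $|w_s|^2=\im w_s$ and $\nu\re w_s=s$. Note that $|1-2i\bar w_s|=1$. Introduce affine coordinates $(Z,W)$ by
\[
z=sZ,\qquad w=w_s+v,\qquad v=\frac{s^{2l}W}{1-2i\bar w_s}.
\]
In these coordinates $\Omega$ becomes
\[
\Omega_s=\left\{\im W>s^{2l}|W|^2+\hat P\left(Z,\,1+\nu s^{-1}\re v\right)\right\}.
\]
Let $g_s$ and $g$ be the potentials \eqref{MA} of $\Omega_s$ and $\Omega_P$. We show that $g_s\to g$ smoothly on compact subsets of $\Omega_P$ as $s\to0$.

Every compact subset of $\Omega_P$ is contained in $\Omega_s$ for small $s$. Lemma \ref{Schwarz}(1), applied on large balls of $\Omega_P$, gives $\limsup g_s\leq g$ locally uniformly.

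Conversely, fix a compact set $K\subset\Omega_P$, a radius $R\geq1$ and $\theta>0$. The function $W$ maps $\Omega_s$ to the upper half-plane. By the Schwarz lemma, $W$ is bounded on the balls of $\Omega_s$ of radius $R$ centered in $K$, uniformly in $s$. The definition of $\Omega_s$ shows that $Z$ is bounded there too, and $v/s\to0$ uniformly there. So for small $s$ the translation by $(0,i\theta)$ maps these balls into $\Omega_P$. Lemma \ref{Schwarz}(1) gives
\[
g(Z,W+i\theta)\leq g_s(Z,W)+C/R\quad\text{on }K .
\]
Since $R$ and $\theta$ are arbitrary, $g_s\to g$ locally uniformly. The bounds on $Z$ and $W$, together with Lemma \ref{Schwarz}(3), bound the matrices $((g_s)_{i\bar j})$ from below on $K$. Their determinants are bounded, so they are bounded from above as well. Lemma \ref{Calabi} now gives smooth convergence.

Therefore the holomorphic sectional curvature of $\Omega_s$ at $(0,iy_*)$ in the direction $\partial_W$ converges to that of $\Omega_P$, which is positive by Lemma \ref{Model}. The corresponding points of $\Omega$ tend to $q=(0,0)\in\partial\Omega$.
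\end{proof}

\end{document}
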